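\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{{\mathbf W}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\sm}{{\mathsf m}}
\newcommand{\D}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Two dimensional gravity waves at low regularity]{Two dimensional gravity waves at low regularity: Strichartz and bilinear estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
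We study two dimensional deep gravity waves in holomorphic coordinates, where scaling corresponds to the Sobolev index $s=1/2$. Ai, Ifrim and Tataru proved local well-posedness for $s\ge3/4$ under a smallness assumption. We prove it on the line for $s\ge5/8$, including the endpoint, and for large data. The index $5/8$ is optimal for well-posedness with weak Lipschitz dependence on the data. We also show that a priori bounds and existence of solutions persist down to $s=7/12$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the free boundary problem for a two dimensional incompressible, irrotational fluid of infinite depth, which moves under gravity and has no surface tension. We ask how rough the initial data can be. In the Sobolev scale introduced below, scaling corresponds to $s=\frac12$. The best local well-posedness result to date, due to Ai, Ifrim and Tataru \cite{AIT}, requires $s\ge\frac34$ and a smallness condition. We have three objectives:
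\begin{enumerate}
\item to prove local well-posedness for $s\ge\frac58$, with no smallness condition;
\item to show that $\frac58$ is optimal, when well-posedness includes Lipschitz dependence on the data in a weaker topology;
\item to obtain a priori bounds and existence below this threshold, for $s\ge\frac7{12}$.
\end{enumerate}

\subsection{A brief history}
The local theory in Sobolev spaces goes back to Nalimov \cite{N} for small data and to Wu \cite{Wu97} for large data. Energy estimates led to $s>1$ in Alazard--Burq--Zuily \cite{ABZ} and to $s=1$ in Hunter--Ifrim--Tataru \cite{HIT}. Strichartz estimates gave $s>\frac{23}{24}$ in \cite{ABZ2} and $s>\frac78$ in Ai \cite{A}. The balanced cubic energy estimates of \cite{AIT} then gave $s\ge\frac34$.

A further improvement by Strichartz estimates is announced in \cite{AIT}. That strategy suggests the range $s>\frac58$, which we believe has been mentioned by those authors in lectures, but we know of no written proof. Ifrim--Pineau--Tataru \cite{IPT} have recently treated dimensions three and higher, and leave two dimensions for later work.

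\subsection{Water waves in holomorphic coordinates}
Let $P$ be the projection to negative frequencies, and $\bar P=I-P$. A function on $\mathbb R$ is holomorphic if its spectrum lies in $(-\infty,0]$. The unknowns are holomorphic functions $(\W,R)$ of $(t,\alpha)$. Here $1+\W$ is the derivative of the conformal parametrization of the surface, and $R$ is the complex velocity. Set
\[
f=\frac1{1+\W},\qquad Y=1-f,\qquad J=|f|^{-2},\qquad b=2\Re P[\bar fR],\qquad D_t=\D_t+b\D_\alpha,
\]
\[
a=2\Re\big(i\bar P[\bar RR_\alpha]\big),\qquad c=1+a,\qquad M=2\Re(\bar fR_\alpha)-b_\alpha .
\]
The equations, derived in \cite{HIT}, are
\begin{equation}\label{ww}
D_t\W+(1+\W)\bar fR_\alpha=(1+\W)M,\qquad D_tR=i-icf.
\end{equation}
They are invariant under the scaling
\begin{equation}\label{scaling}
(\W,R)(t,\alpha)\to(\W,\Lambda^{-\frac12}R)(\Lambda^{\frac12}t,\Lambda\alpha).
\end{equation}

\subsection{Function spaces and control norms}
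We work in $\bH^s=H^s\times H^{s+\frac12}$. This differs from the space $\mathcal H^s$ of \cite{AIT} only by the low frequency requirement $R\in L^2$, which fixes the additive constant in $R$. Data are \emph{admissible} if the extension of $1+\W$ to the lower half-plane is bounded away from zero. Admissible data and solutions are \emph{regular} if they belong to every $\bH^n$. The control norms, and the weak norm used for differences, are
\[
A_\sigma=\|\W\|_{\dot B^\sigma_{\infty,2}}+\|R\|_{\dot B^{\sigma+\frac12}_{\infty,2}},\qquad
\|(\W,R)\|_{\rm w}=\|\D_\alpha^{-1}(\W,R)\|_{\bH^{\frac14}}.
\]
Unless stated otherwise, implicit constants depend on a number $K_*$ such that
\begin{equation}\label{Kstar}
\|(\W,R)(t)\|_{\bH^{\frac{13}{24}}}+\|Y(t)\|_{L^\infty}\le K_*.
\end{equation}

We use the following theory of regular solutions from \cite{HIT}; see also \cite[Theorem 1 and Section 7]{AIT}. Regular data generate unique local regular solutions. These depend continuously on the data in $\bH^n$, $n\ge2$, and smoothly on parameters. Under \eqref{Kstar}, their $\dot H^n\times\dot H^{n+\frac12}$ norms, for integers $n\ge1$, grow at most by a factor $C\exp(C\int A_{\frac12}dt)$, and they can be continued as long as this factor is finite.

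\subsection{The main results}
We first recall the result to be improved.

\begin{theorem}[\cite{AIT}]
The system \eqref{ww} is locally well-posed in $\mathcal H^s$, $s\ge\frac34$, for data such that $\|(\W,Y)\|_{L^\infty}+\||D|^{\frac12}R\|_{L^\infty\cap B^0_{\infty,2}}$ is small.
\end{theorem}

As in \cite{AIT}, rough solutions in the next theorem are the unique limits of regular solutions.

\begin{theorem}\label{t:lwp}
Let $s\ge\frac58$, let $(\W_0,R_0)\in\bH^s$ be admissible, and suppose that $\|(\W_0,R_0)\|_{\bH^{5/8}}+\|Y_0\|_{L^\infty}\le K_0$. There are a time $T=T(K_0)>0$ and a neighborhood $\mathcal U$ of the data in $\bH^s$ with the following properties.

(i) Regular data in $\mathcal U$ generate regular solutions on $[0,T]$, and the solution map extends continuously to a map $\mathcal U\to C([0,T];\bH^s)$.

(ii) If $s\le\frac78$, the solutions satisfy the energy and Strichartz bounds
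\[
\|(\W,R)\|_{L^\infty\bH^s}+\|A_{s-\frac38}\|_{L^4(0,T)}\ls_{K_0}\|(\W,R)(0)\|_{\bH^s}.
\]

(iii) Any two solutions with data in $\mathcal U$ satisfy
\begin{equation}\label{lip}
\sup_{t\le T}\|(\W^1-\W^2,R^1-R^2)(t)\|_{\rm w}\ls_{K_0}\|(\W^1-\W^2,R^1-R^2)(0)\|_{\rm w}.
\end{equation}
\end{theorem}

The Strichartz bound has the same number of derivatives as for the linear flow. Weak Lipschitz dependence is part of the enhanced Hadamard notion of well-posedness used in \cite{primer,IPT}. For this notion, Theorem \ref{t:lwp} is sharp.

\begin{theorem}\label{t:sharp}
Let $\frac12<s<\frac58$ and $T>0$. There is a sequence of pairs of regular solutions on $[0,T]$, with data tending to zero in $\bH^s$, for which $\|A_{\frac14}\|_{L^2(0,T)}$ and the ratio of the left to the right side of \eqref{lip} both tend to infinity. The same holds with $\|\cdot\|_{\rm w}$ replaced by any $\bH^\sigma$ norm.
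\end{theorem}

Nevertheless, the lifespan is controlled by a weaker norm.

\begin{theorem}\label{t:apriori}
Let $\frac7{12}\le s\le\frac58$, let $(\W_0,R_0)\in\bH^s$ be admissible, and suppose that $\|(\W_0,R_0)\|_{\bH^{7/12}}+\|Y_0\|_{L^\infty}\le K_0$. Then \eqref{ww} has a solution in $C([0,T];\bH^s)$, $T=T(K_0)$, with
\[
\|(\W,R)\|_{L^\infty\bH^s}+\|A_{s-\frac5{12}}\|_{L^6(0,T)}\ls_{K_0}1+\|(\W_0,R_0)\|_{\bH^s}.
\]
For regular data, the regular solution exists on $[0,T]$ and obeys this bound. In particular, regular data of size $\epsilon\ll1$ in $\bH^{7/12}$ have lifespan $\gtrsim\epsilon^{-6}$.
\end{theorem}

\begin{remark}
In the last assertion the novelty is the regularity, which matches the time scale under \eqref{scaling}. For data which are small in high Sobolev norms, see Zheng \cite{Z} for the $\epsilon^{-4}$ lifespan, and Deng--Ionescu--Pusateri \cite[Theorem 1.2]{DIP} for the extended lifespans given by their quintic energy inequality.
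\end{remark}

\begin{remark}
We neither prove nor disprove uniqueness and continuous dependence for $s<\frac58$, and we have no existence result for $s<\frac7{12}$. The $\epsilon^{-8}$ lifespan conjectured in \cite{ITfoc,IPT} would correspond to $s=\frac9{16}$. The periodic case is not treated.
\end{remark}

\subsection{The structure of the paper}
Sections \ref{s:tools} and \ref{s:bounds} contain multilinear estimates, and introduce a coordinate in which the advection field is cubic. The use of such nearly Lagrangian coordinates goes back to Wu \cite{Wu09}. In Section \ref{s:lin} we write the linearized equations, and with them the full equations, in an exact cubic form. This is a linearized counterpart of identities of Wu \cite{Wu20}. It leads in Section \ref{s:energy} to a large data version of the balanced energy estimates of \cite{AIT}.

Section \ref{s:str} proves the Strichartz estimates with a phase space transform, in the spirit of \cite{KT}. The idea of using local smoothing to control the coefficients along wave packets comes from Ai \cite{A}. Section \ref{s:bil} adapts the interaction Morawetz method of Planchon--Vega \cite{PV}, in the density-flux form of Ifrim--Tataru \cite{ITfoc,ITq}; an advected version in higher dimensions appears in \cite{IPT}. The main theorems are deduced in Section \ref{s:lwp}.

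\section{Norms and multilinear estimates}\label{s:tools}

\subsection{Envelopes and local averages}
Frequencies $\la,\mu,\nu$ range over $2^{\mathbb Z}$. We write $g_\la=P_\la g$ for the Littlewood--Paley pieces in $\alpha$, and $\|\cdot\|_p$ for the $L^p(\mathbb R)$ norm. We set $\la\wedge\mu=\min(\la,\mu)$, $k_\la(y)=\la\langle\la y\rangle^{-100}$ and $\delta_yg(\alpha)=g(\alpha)-g(\alpha-y)$.

A sequence $\om_\la$ is \emph{of class} $[\sigma_0,\sigma_1]$ if $\la^{\sigma_0}\om_\la$ is nonincreasing and $\la^{\sigma_1}\om_\la$ is nondecreasing. The $[\sigma_0,\sigma_1]$ \emph{envelope} of a sequence $x_\la\ge0$ is
\[
\om_\la=\sum_\mu\min\{(\mu/\la)^{\sigma_0},(\mu/\la)^{\sigma_1}\}x_\mu .
\]
It is of this class, and $\|\la^\sigma\om_\la\|_{\ell^2}\approx\|\la^\sigma x_\la\|_{\ell^2}$ for $\sigma_0<\sigma<\sigma_1$.

If $\varphi$ is bounded and holomorphic, then
\begin{equation}\label{toep}
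P[\bar\varphi g]=P[\bar\varphi Pg],\qquad P_\la P[\bar\varphi g]=P_\la P[\bar\varphi g_{\gtrsim\la}].
\end{equation}
Hence $P\bar\varphi$ preserves envelope bounds with $\sigma_0>0$, and is bounded on $H^\sigma$ for $\sigma\ge0$. On holomorphic functions, the inverse of $P\bar f$ is $P(1+\bar\W)$.

We use the local averages
\[
\cM_\la g(\alpha)^2=\int\frac{\la|g(\alpha-y)|^2}{\langle\la y\rangle^{5/2}}dy,\qquad
\osc_\la g(\alpha)^2=\inf_{\zeta\in\mathbb C}\int\frac{\la|g(\alpha-y)-\zeta|^2}{\langle\la y\rangle^{10}}dy .
\]
Both are bounded on $L^p$ for $2\le p\le\infty$. They change by bounded factors under bi-Lipschitz changes of variable. Moving the base point by $y$ costs a factor $\langle\la y\rangle^{5/4}$, respectively $\langle\la y\rangle^5$. If $m\in C_c^\infty$ and $m(0)=0$, then $|m(D/\la)g|\ls\osc_\la g\ls\cM_\la g$. It follows that, if $g^\mu$ has frequency $\ls\mu$,
\begin{equation}\label{osc}
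\osc_\la\sum_\mu g^\mu\ls\sum_\mu\min(1,\mu/\la)\,\cM_{\la\wedge\mu}g^\mu .
\end{equation}
We also have
\begin{equation}\label{oscP}
\osc_\la\bar Pg\ls\cM_\la g.
\end{equation}
Indeed, the $L^2$ average of $g$ on the interval of radius $2^j/\la$ is $O(2^{3j/4}\cM_\la g)$. By the usual splitting for the Hilbert transform, the mean oscillation of $\bar Pg$ there is $\ls\sum_{i\ge j}2^{j-i}2^{3i/4}\cM_\la g$.

\begin{lemma}\label{l:change}
Let $x=X(\alpha)$ with $\kappa=X_\alpha\approx1$, and let $\kappa_0=\kappa_0(\alpha,\la)$ attain the infimum in $\osc_\la\kappa(\alpha)$. Uniformly for $m$ in bounded subsets of $C_c^\infty(\mathbb R\setminus0)$, we have at the point $\alpha$
\[
|m(D_x/\la)g-m(D_\alpha/\kappa_0\la)g|\ls\osc_\la\kappa\,\osc_\la g .
\]
\end{lemma}

\begin{proof}
The difference is the integral of $g(\alpha-y)$ against
$\la\check m(\la\delta_yX)\kappa(\alpha-y)-\la\check m(\la\kappa_0y)\kappa_0$.
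This kernel has mean zero. Since $|\delta_yX-\kappa_0y|\ls\la^{-1}\langle\la y\rangle^6\osc_\la\kappa$, it is bounded by a multiple of $k_\la(y)(|\kappa(\alpha-y)-\kappa_0|+\osc_\la\kappa)$. Now apply Cauchy--Schwarz.
\end{proof}

\subsection{Multilinear forms}
Define
\[
\{g^1,\dots,g^n\}=\frac1{2\pi}\int\delta_yg^1\cdots\delta_yg^n\,\frac{dy}{y^2}.
\]
For $n=1$ the principal value gives the operator $\frac12|D|=\frac i2\D-i\D\bar P$. Expanding the product expresses the cases $n=2,3$ through this operator, and the contributions of the derivation $\frac i2\D$ cancel. For holomorphic $g^1,g^2$ and arbitrary $g$ we obtain
\begin{align}
i\{g^1,g\}&=g^1\D\bar Pg-\D\bar P(g^1g),\label{id2}\\
P\{g^1,g^2,g\}&=iP\big[g^1\D\bar P(g^2g)+g^2\D\bar P(g^1g)-g^1g^2\D\bar Pg\big].\label{id3}
\end{align}
In particular, $a=\{R,\bar R\}\ge0$ and $M=-2\Im\{R,\bar Y\}$. We also need
\[
\mathcal C(b,g^1,g^2):=b\D\{g^1,g^2\}-\{b\D g^1,g^2\}-\{g^1,b\D g^2\}=-\frac1{2\pi}\int\frac{\delta_yb}{y^2}\,\D_y(\delta_yg^1\delta_yg^2)\,dy .
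\]

The next lemma and Lemma \ref{l:aN} use only H\"older's inequality and the bound
\begin{equation}\label{av}
\Big\|\Big(\int k(y)|g(\cdot-\vartheta y)|^pdy\Big)^{\frac1p}\Big\|_p\ls\|k\|_{L^1}^{\frac1p}\|g\|_p,\qquad 0\le\vartheta\le1,
\end{equation}
for even $k\ge0$ which decrease in $|y|$. They therefore also hold for the norms $\cX^p$ of Section \ref{s:str}.

\begin{lemma}\label{l:multi}
Let $g^j$ have frequency $\ls\nu_j$, where $\nu_1\le\nu_2\le\nu_3$, and let $\|g^j\|_{p_j}\le1$. For $\varepsilon>0$, with $p\ge1$ given in each case by H\"older's relation,
\[
\|\{g^1,g^2\}\|_p,\ \|\{g^1,g^2,g^3\}\|_p\ls\nu_1\Big(\frac{\nu_2}{\nu_1}\Big)^\varepsilon,\qquad
\|\mathcal C(g^1,g^2,g^3)\|_p\ls\nu_1\nu_2\Big(\frac{\nu_3}{\nu_1}\Big)^\varepsilon .
\]
The last bound holds for any order of the arguments.
\end{lemma}

\begin{proof}
By \eqref{av} and $\delta_yg=y\int_0^1\D g(\cdot-\vartheta y)d\vartheta$, each $\delta_yg^j$ counts as $\min(1,\nu_j|y|)$. Integration in $y$ gives the first two bounds. In $\mathcal C$, if necessary, we first integrate by parts so that $\D_y$ does not fall on $g^3$. The integrand then counts as $\nu_2\min(1,\nu_1|y|)\min(1,\nu_3|y|)y^{-2}$.
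\end{proof}

\section{Water wave related bounds}\label{s:bounds}

From here through Section \ref{s:bil}, $(\W,R)$ is a regular solution satisfying \eqref{Kstar}. Put
\[
U=P[\bar fY],\qquad V=P[\bar fR],\qquad z_\la=|Y_\la|+|U_\la|+\la^{\frac12}(|R_\la|+|V_\la|).
\]
Then $b=V+\bar V$ and $J^{-1}=1-U-\bar U$. By \eqref{toep} and $|\delta_yY|\approx|\delta_y\W|$, the bounds $\|z_\la\|_p\ls\om_\la$ and $\|\W_\la\|_p+\la^{1/2}\|R_\la\|_p\ls\om_\la$ are equivalent when the class of $\om$ lies in $(0,1)$.

Let $h_\la(t)$ be the $[0.01,0.4]$ envelope of $\|z_\la(t)\|_\infty$. By \eqref{Kstar} and interpolation,
\[
\sum_\la\|z_\la\|_\infty\ls1,\qquad h_\la\ls\la^{-\frac1{24}},\qquad A_{\frac16}^3\ls A_{\frac14}^2,
\]
and $\|\la^\sigma h_\la\|_{\ell^2}\approx A_\sigma$ for $0.01<\sigma<0.4$. We decompose $a=\sum a^\mu$, where $a^\mu$ collects the terms of $\{R,\bar R\}$ whose larger input frequency is $\mu$. We fix a large dyadic constant $L=L(K_*)$ and set
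\[
a^{(\la)}=\sum_{\mu<\la/L}a^\mu=\{R_{<\la/L},\bar R_{<\la/L}\}\ge0 .
\]

Our new coordinate is
\[
x=X(t,\alpha)=\int_0^\alpha\kappa\,d\alpha',\qquad\kappa=cJ\approx1.
\]
We keep the same names for functions of $(t,\alpha)$ and of $(t,x)$. By \eqref{ww} we have $D_tJ+b_\alpha J=JM$. Hence, in the coordinates $(t,x)$,
\[
J^{-1}\D_\alpha=c\,\D_x,\qquad D_t=\D_t+\beta\D_x,\qquad\beta_x=N:=M+c^{-1}D_ta .
\]

\begin{lemma}\label{l:aN}
Suppose $\|z_\la\|_{p_j}\le\om^j_\la$ for $j=1,2$, where the class of $\om^1$ lies in $(0,\frac12)$ and that of $\om^2$ lies in $(0,1)$. Below, $p\ge1$ is given by H\"older's relation.

a) We have $\|a^\mu\|_{p_j}\ls\om_\mu^j$ and $\|a^\mu\|_p\ls\om^1_\mu\om^2_\mu$.

b) The function $N$ is a linear combination of terms $E/c$, $fE/c$ and their conjugates. Here $E=\sum E^\mu$, each $E^\mu$ has frequency $\ls\mu$, and
\[
\|E^\mu\|_p\ls\mu^{\frac12}(\om^1_\mu)^2\om^2_\mu+\|A_{\frac16}^3Y_\mu\|_p .
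\]
\end{lemma}

\begin{proof}
Part a) follows from Lemma \ref{l:multi} by summing over the lower frequency. For b), use $D_tR=i-icf$ and $\delta_y(cf)=c\,\delta_yf+f\delta_ya-\delta_ya\,\delta_yf$. The first term contributes $-cM$ to $D_ta$, so
\[
cN=2\Im\big(f\{a,\bar R\}+\{a,Y,\bar R\}\big)+\mathcal C(b,R,\bar R).
\]
Let $E$ be one of these three forms, and $E^\mu$ its part with largest input frequency $\mu$. Up to the $\varepsilon$ powers in Lemma \ref{l:multi}, the terms of $\{a,\bar R\}$ are bounded by
\[
\nu(\om^1_\nu)^2\mu^{-\frac12}\om^2_\mu+\nu^{\frac12}\om^1_\nu\om^1_\mu\om^2_\mu,
\]
and those of $\mathcal C$ by $(\nu_1\nu_2/\mu)^{1/2}\om^1_{\nu_1}\om^1_{\nu_2}\om^2_\mu$. All lower frequencies sum geometrically. In $\{a,Y,\bar R\}$ we discard the gain from $\delta_yY$. If $Y$ does not have the top frequency, we put it in $L^\infty$ and obtain the same bound as for $\{a,\bar R\}$. Otherwise we put $a$ and $R$ in $L^\infty$, and they contribute $\sum\nu^{1/2}h_\nu^3\ls A_{1/6}^3$.
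\end{proof}

We record some consequences. For $0.01<\sigma<0.4$, the functions $a$ and $a^{(\la)}$ have $\dot C^{2\sigma}$ norm $\ls A_\sigma^2$. Moreover,
\begin{gather}
|a-a^{(\la)}|+\osc_\la a+\osc_\la a^{(\la)}\ls h_\la^2,\qquad\osc_\la\kappa\ls\osc_\la Y+\osc_\la a\ls\min(1,h_\la),\label{abd}\\
\|N\|_\infty\ls A_{\frac16}^3,\qquad|\delta_yN|\ls\sum_E|\delta_yE|+A_{\frac16}^3(|\delta_yY|+|\delta_ya|).\label{Nbd}
\end{gather}

\section{The linearized equations}\label{s:lin}

Let $(w,r)$ be the holomorphic linearized variables of \cite{HIT}, \cite[Section 4]{AIT}. The corresponding variation of $(\W,R)$ is
\begin{equation}\label{var}
(w_\alpha,\ f(r_\alpha+R_\alpha w)).
\end{equation}
The linearized equations, as computed there, say that $(1+\bar\W)D_tw+r_\alpha+R_\alpha w$ is real and $D_tr-icfw$ is imaginary. The first equation in \eqref{ww} is equivalent to $(D_t+b_\alpha)(1+\W)=\bar R_\alpha$. Therefore $\eta=\Im(w(1+\bar\W))$ satisfies
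\begin{equation}\label{lin}
(D_t+b_\alpha)\eta+\Im r_\alpha=0,\qquad D_t\Re r+cJ^{-1}\eta=0 .
\end{equation}
We introduce the variables
\[
\rho=2ifP\eta,\qquad u=P[\bar f\rho],\qquad v=r-P[R\bar\rho].
\]
This change is invertible with no smallness assumption, since
\[
\rho=P[(1+\bar\W)u],\qquad w=2i(1+\W)P\,\Im(\bar f\rho).
\]
Multiplication by $f^{\pm1}$ and their conjugates is bounded on $H^{1/4}$. Also $\rho\mapsto P[R\bar\rho]$ maps $H^{1/4}$ to $H^{3/4}$, because $R\in H^{25/24}$ carries the top frequency. Hence $\|(u,v)\|_{\bH^{1/4}}\approx\|(w,r)\|_{\bH^{1/4}}$.

By translation invariance, $(w,r)=(\W,R)$ is a solution. For it, $\eta=\Im\W$ and $(\rho,u,v)=(Y,U,V)$.

\begin{proposition}\label{p:cubic}
We have
\[
D_tu+c\,v_x=iF_1+G_1,\qquad D_tv-iu=iF_2+G_2,
\]
where $F_j=P[\bar f\cT_j]$ and
\begin{align*}
\cT_1&=\{\rho,Y,\bar R\}-\{\rho,R,\bar Y\},&G_1&=\bar P[\bar Vu_\alpha-\bar Uv_\alpha],\\
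\cT_2&=\{R,\rho,\bar R\}-\{R,R,\bar\rho\},&G_2&=\bar P[\bar Vv_\alpha].
\end{align*}
\end{proposition}

\begin{proof}
The antiholomorphic parts follow from the formulas for $b$ and $J^{-1}$. For the holomorphic parts, note that $b-\bar fR$ is antiholomorphic, so that
\begin{equation}\label{PDP}
PD_tPg=P[D_tg-\bar fR\,\D\bar Pg].
\end{equation}
Since $\Im(\rho/f)=\eta$, the function
\[
(D_t+b_\alpha)(\rho/f)+r_\alpha=f^{-1}D_t\rho+\rho\bar R_\alpha+r_\alpha
\]
is real. Its $\bar P$ projection is $\D\bar P[b\rho/f]=\D\bar P[\bar R\rho]$, so it equals $\D(\bar P[\bar R\rho]+P[R\bar\rho])$. By \eqref{id2},
\[
D_t\rho=-f(v_\alpha+i\{\rho,\bar R\}).
\]
The case $\rho=Y$ gives $D_t\bar f=\bar f(\D\bar P[f\bar R]+i\{R,\bar f\})$. Now \eqref{PDP} and \eqref{id2} show that $P[D_tu+J^{-1}v_\alpha]$ is $P\bar f$ applied to
\[
\big(f\D\bar P(\rho\bar R)+\rho\D\bar P(f\bar R)-f\rho\bar R_\alpha\big)-\big(\rho\D\bar P(R\bar f)+R\D\bar P(\rho\bar f)-\rho R\bar f_\alpha\big).
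\]
By \eqref{id3} and \eqref{toep}, the result is $iF_1$.

Next, $D_tr-ic\bar f\rho$ is imaginary by \eqref{lin}, and its $\bar P$ projection is $\bar P[f\bar Rr_\alpha-ic\bar f\rho]$. This gives the first line below, and \eqref{PDP} gives the second:
\begin{align*}
PD_tr&=P[ic\bar f\rho-\bar fR\bar r_\alpha-icf\bar\rho],\\
PD_tP[R\bar\rho]&=P\big[-icf\bar\rho-\bar fR\big(\bar v_\alpha-i\{R,\bar\rho\}+\D\bar P(R\bar\rho)\big)\big].
\end{align*}
We subtract, and use $c=1+\{R,\bar R\}$ and $\bar r-\bar v=\bar P[\bar R\rho]$. Then $PD_tv-iu$ is $P\bar f$ applied to
\[
\big(2R\D\bar P(R\bar\rho)-R^2\bar\rho_\alpha\big)-\big(\rho\D\bar P(R\bar R)+R\D\bar P(\rho\bar R)-\rho R\bar R_\alpha\big).
\]
By \eqref{id3}, the result is $iF_2$.
\end{proof}

\section{Energy estimates}\label{s:energy}

\subsection{Reduction to frequency localized equations}
We fix a time and treat two settings together.

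\textbf{(N)} Here $(\rho,u,v)=(Y,U,V)$, and $\om$ is any sequence of class $[0.55,0.9]$ with $\|z_\la\|_2\le\om_\la$. Then $\|\osc_\la\kappa\|_2\ls\om_\la$.

\textbf{(L)} Here $(w,r)\in H^\infty$ is any linearized solution, and $\cB=\|(u,v)\|_{\dot H^{1/4}\times\dot H^{3/4}}$. We let $\om$ be the $[0.01,0.4]$ envelope of
\[
\|u_\la\|_2+\la^{\frac12}\|v_\la\|_2+\cB A_{\frac14}^{-1}\|z_\la\|_\infty.
\]
Then $\|\la^{1/4}\om_\la\|_{\ell^2}\approx\cB$, $\cB h_\la\le A_{1/4}\om_\la$ and $\|\rho_\la\|_2\ls\om_\la$.

Define
\[
o_\la=\sum_\nu\min(1,\nu/\la)^{\frac12}\cM_{\nu\wedge\la}\big(|\rho_\nu|+|u_\nu|+\nu^{\frac12}|v_\nu|\big).
\]
By \eqref{osc}, this dominates $\osc_\la\rho$, $\osc_\la u$ and $\la^{1/2}\osc_\la v$. In case (N) we have $o_\la\ls\min(1,h_\la)$, and in case (L) we have $\|o_\la\|_2\ls\om_\la$. In both cases,
\begin{equation}\label{kerr}
\|o_\la\osc_\la\kappa\|_2\ls\min(1,h_\la)\,\om_\la .
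\end{equation}
By Lemma \ref{l:change}, the Littlewood--Paley pieces of $u$ and $v$ in $x$ therefore have $L^2$ norms $O(\om_\la)$ and $O(\la^{-1/2}\om_\la)$.

Let $\cT_1^\mu$ collect the dyadic terms of $\cT_1$ with largest input frequency $\mu$. Define $\cT_2^\mu$ in the same way, but omit the terms where both copies of $R$ have frequency $<\mu/L$. In the omitted terms, $y\mapsto y^{-2}\delta_yR\,\delta_y\bar R$ has frequency $\ll\mu$, so its integral against $\rho_\mu(\alpha-y)$ vanishes. They therefore add up to $a^{(\mu)}\rho_\mu$ plus an antiholomorphic function. Consequently, if $\Pi$ is a multiplier in $\alpha$ supported at negative frequencies $\approx\mu$, and $a_0$ is a constant, then
\begin{equation}\label{F2}
\Pi(F_2-a_0u)=\sum_{\nu\gtrsim\mu}\Pi\big[\bar f\,\cT_2^\nu+\bar f(a^{(\nu)}-a_0)\rho_\nu\big].
\end{equation}
Here $\cT_2^\nu$ may be replaced by $P\cT_2^\nu$. We always take $a_0$ to be the value of $a^{(\la)}$ at the base point. The errors in our reduction are measured by
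\begin{align*}
q^1_\la&=\|P\cT_1^\la\|_2+\la^{\frac12}\|P\cT_2^\la\|_2+\la^{\frac12}\sum_{\nu\gtrsim\la}\|(a^{(\nu)}-a^{(\la)})\rho_\nu\|_2,\\
q^2_\la&=\|\osc_\la\kappa\,(\osc_\la G_1+\la^{\frac12}\osc_\la G_2)\|_2,\\
q^3_\la&=\la^{\frac12}\|o_\la(\osc_\la a+\osc_\la a^{(\la)})\|_2,\\
q^4_\la&=\|N\|_\infty\om_\la+\la^{\frac12}\|\osc_\la N\osc_\la v\|_2+\la^{\frac12}\|\osc_\la\kappa\,\osc_\la(F_2-a_0u)\|_2 .
\end{align*}

\begin{lemma}\label{l:red}
Let $S=m(D_x/\la)$, with $m$ smooth and supported in $[-2,-\frac12]$. Then
\[
\|D_tSu+c\,\D_xSv\|_2+\la^{\frac12}\|D_tSv-i(1+a^{(\la)})Su\|_2\ls Q_\la:=\sum_\mu\min\Big(1,\frac\mu\la\Big)\sum_{j=1}^4q^j_\mu .
\]
\end{lemma}

\begin{proof}
We apply $S$ in Proposition \ref{p:cubic}. Since $P[\bar f\cT_1^\mu]$ has frequency $\ls\mu$, the term $SF_1$ is bounded by \eqref{osc} and $q^1$. Since $G_j$ is antiholomorphic, Lemma \ref{l:change} bounds $SG_j$ by $q^2$.

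For $SF_2-a^{(\la)}Su$ we apply Lemma \ref{l:change} at each point to $F_2-a_0u$. The error belongs to $q^4$. The main term is given by \eqref{F2}, where we split
\[
a^{(\nu)}-a_0=(a^{(\nu)}-a^{(\la)})+(a^{(\la)}-a_0).
\]
The last part contributes $O(o_\la\osc_\la a^{(\la)})$, and everything else belongs to $q^1$.

There remain the commutators $[S,a]\D_xv$ and $[S,\beta]\D_xg$, with $g=u,v$. Here we decompose in $x$ frequency. In the first one, the frequencies $\ls\la$ of $\D_xv$ are bounded by $\la\osc_\la v$, and contribute $\la\|\osc_\la a\osc_\la v\|_2\ls q^3_\la$. A frequency $\mu\gg\la$ must be matched by a frequency $\approx\mu$ in $a$, and contributes $q^3_\mu$. In the second one, each piece of $g$ at frequency $\gtrsim\la$ contributes $\|N\|_\infty$ times its $L^2$ norm. The frequencies $\ll\la$ force $\beta$ to have frequency $\approx\la$, and contribute $\|\osc_\la N\osc_\la g\|_2$. These terms are controlled by $q^4$.
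\end{proof}

\begin{lemma}\label{l:q}
In both settings $Q_\la\ls A_{\frac14}^2\om_\la$. In case (N), moreover, $q^4_\la\ls A_{\frac16}^3\om_\la$.
\end{lemma}

\begin{proof}
\emph{The term $q^1$.} The form $\cT_1$ contains one $R$. The form $\cT_2^\la$ contains two, one of which has frequency $\gtrsim\la$. By Lemma \ref{l:multi}, a term of $\cT_1^\la$ or $\la^{1/2}\cT_2^\la$ with frequencies $\nu_1\le\nu_2\le\la$ is therefore bounded by
\begin{equation}\label{weight}
\nu_1^{\frac12}(\nu_2/\nu_1)^\varepsilon
\end{equation}
times the three envelopes. We put the top factor in $L^2$ in case (N), and $\rho$ in $L^2$ in case (L). Schur's test in $\nu_1,\nu_2$ gives $A_{1/4}^2\om_\la$ or $A_{1/4}\cB h_\la$. The last part of $q^1$ is handled by \eqref{abd}.

\emph{The term $q^2$.} We have $G_1=\bar Pg$ with $g=\sum_{\nu\le4\mu}(\bar V_\mu\D u_\nu-\bar U_\mu\D v_\nu)$. The same restriction on frequencies holds in $G_2$. In case (N), $\|g\|_\infty\ls A_{1/4}^2$ and $\|P_\la G_2\|_\infty\ls h_\la^2$. In case (L), $\|g\|_2\ls A_{1/4}\cB$ and $\|P_\la G_2\|_2\ls h_\la\om_\la$. We conclude by \eqref{oscP} and \eqref{osc}, putting $\osc_\la\kappa$ in $L^2$, respectively in $L^\infty$.

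\emph{The term $q^3$.} In case (L) use \eqref{abd}. In case (N), $\|z_\la\|_6\ls\tilde\om_\la:=(A_{1/4}\la^{-1/4})^{2/3}\om_\la^{1/3}$, whose class lies in $(0,\frac12)$. Thus $\|o_\la\|_6\ls\tilde\om_\la$. By Lemma \ref{l:aN}, the two oscillations have $L^3$ norm $\ls\tilde\om_\la^2$.

\emph{The term $q^4$.} For the terms containing $N$, \eqref{Nbd} suffices in case (L). In case (N) we also use
\[
\|\osc_\la N\|_2\ls(A_{\frac16}^2\la^{\frac16}+A_{\frac16}^3)\om_\la,\qquad\la^{\frac12}\osc_\la V\ls\min(1,A_{\frac16}\la^{-\frac16}).
\]
For the last term we use \eqref{F2} with $\Pi=P_\mu P$, together with
\[
|a^{(\nu)}(\alpha-y)-a_0|\ls A_\sigma^2\big(|y|+(\la\wedge\mu)^{-1}\big)^{2\sigma},\qquad\nu\gtrsim\mu .
\]
In case (N) take $\sigma=\frac16$. By \eqref{weight} we have $\|\cT_2^\nu\|_\infty\ls A_{1/6}^3\nu^{-1/2}$, so
\[
\cM_{\la\wedge\mu}P_\mu(F_2-a_0u)\ls A_{\frac16}^3(\la\wedge\mu)^{-\frac13}\mu^{-\frac16}.
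\]
By \eqref{osc}, $\osc_\la(F_2-a_0u)\ls A_{1/6}^3\la^{-1/2}$, which suffices. In case (L) take $\sigma=\frac14$. The same average then has $L^2$ norm $\ls A_{1/4}^2(\la\wedge\mu)^{-1/2}\om_\mu$, and we use \eqref{osc} and $\osc_\la\kappa\ls1$.
\end{proof}

Let $S_\la$ be the Littlewood--Paley projection in $x$ to negative frequencies of size $\la$. The diagonal variables are
\[
\phi_\la^\pm=S_\la u\pm|D_x|^{\frac12}S_\la v.
\]
For a fixed \emph{wave} $\psi=\phi^\pm_\la$, write $\tau=\pm|D_x|^{1/2}$ and $\psi_k=\tau^k\psi$. Then $\D_x\psi_k=-i\psi_{k+2}$. Lemma \ref{l:red} gives
\begin{equation}\label{wave}
D_t\psi_k=i\Big(1+\frac{a+a^{(\la)}}2\Big)\psi_{k+1}-i\,\frac{a-a^{(\la)}}2\,\tau^{k+1}\phi^\mp_\la+O_{L^2}(\la^{\frac k2}Q_\la).
\end{equation}
By \eqref{abd} and Lemma \ref{l:q}, this implies
\begin{equation}\label{wave2}
\|D_t\psi_k-ic\,\psi_{k+1}\|_2\ls\la^{\frac k2}A_{\frac14}^2\om_\la .
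\end{equation}

\subsection{Return to the original variables}

\begin{lemma}\label{l:inv}
Consider case (N). Let $\nu\approx\la$ and $k\le2$. Let $m$ be the symbol of $\D^kP_\nu P$, and $\kappa_0=\kappa_0(\alpha,\la)$. Then
\[
\D_\alpha^k(U_\nu,V_\nu)=m(\kappa_0D_x)(U,V),\qquad\D_\alpha^k(Y_\nu,R_\nu)=(1+\bar\W)\,m(\kappa_0D_x)(U,V),
\]
up to errors bounded by $(\la^ke_\la,\la^{k-1/2}e_\la)$, where $\|e_\la\|_\infty\ls h_\la^2$ and $\|e_\la\|_2\ls h_\la\om_\la$. In particular,
\begin{equation}\label{inv}
z_\la\ls\sum_{\mu\approx\la,\,\pm}\cM_\la\phi_\mu^\pm+e_\la .
\end{equation}
\end{lemma}

\begin{proof}
The first relation is Lemma \ref{l:change}. For the second, write $(Y,R)=P[(1+\bar\W)(U,V)]$, use \eqref{toep}, and commute $\bar\W$ with $\D^kP_\nu P$. This adds $h_\la\int k_\la|\delta_y\W|dy$ to $e_\la$.
\end{proof}

\begin{proposition}\label{p:energy}
Under \eqref{Kstar}, we have
\[
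\|(w,r)(t)\|_{\bH^s}\ls\exp\Big(C\int_0^t(1+A_{\frac14}^2)\,dt'\Big)\|(w,r)(0)\|_{\bH^s}.
\]
This holds for any $H^\infty$ linearized solution if $s=\frac14$, and for $(w,r)=(\W,R)$ if $\frac58\le s\le\frac78$.
\end{proposition}

\begin{proof}
In case (N), let $\om$ be the $[0.55,0.9]$ envelope of $\|z_\la\|_2$. In both cases we have $\|\la^s\om_\la\|_{\ell^2}\ls\|(u,v)\|_{\bH^s}\approx\|(w,r)\|_{\bH^s}$. We claim that
\[
\|(u,v)\|_{\bH^s}\approx\|\la^s\phi^\pm_\la\|_{\ell^2L^2}+\|(\eta,\Re r)\|_{H^{-1}}.
\]
One direction has already been shown. For the other, Lemma \ref{l:change} and \eqref{kerr} give
\[
\|u_\la\|_2+\la^{\frac12}\|v_\la\|_2\ls\sum_{\mu\approx\la,\,\pm}\|\phi_\mu^\pm\|_2+\la^{-\frac1{24}}\om_\la .
\]
Above a large fixed frequency, the last term is absorbed. The remaining frequencies are bounded by $\|(u,v)\|_2\ls\|(\eta,\Re r)\|_2$, which we interpolate between $H^{-1}$ and $H^{1/4}$. This proves the claim.

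The commutator of $c$ with a frequency localized $|D_x|^{1/2}$ has norm $\ls\|a\|_{\dot C^{1/2}}\ls A_{1/4}^2$. Together with \eqref{wave2} and \eqref{Nbd}, this gives
\begin{equation}\label{dyen}
\frac d{dt}\|\phi^\pm_\la\|_{L^2(dx)}\ls A_{\frac14}^2\om_\la .
\end{equation}
Since $b\in H^1$, \eqref{lin} gives
\begin{equation}\label{low}
\|\D_t(\eta,\Re r)\|_{H^{-1}(d\alpha)}\ls\|(w,r)\|_{\bH^{1/4}}.
\end{equation}
We conclude by Gronwall's inequality.
\end{proof}

\section{Strichartz estimates}\label{s:str}

\begin{proposition}\label{p:str}
Let $T\le1$, and assume $\|(\W,R)\|_{\bH^{5/8}}+\|Y\|_{L^\infty}\le K$ on $[0,T]$. If $\theta=\|A_{\frac14}\|_{L^3(0,T)}$ is small enough, depending on $K$, then
\[
\|A_{s-\frac38}\|_{L^4(0,T)}\ls_K\|(\W,R)\|_{L^\infty\bH^s},\qquad\tfrac58\le s\le\tfrac78 .
\]
\end{proposition}

In this section constants depend on $K$, and $\om(t)$ is the $[0.55,0.9]$ envelope of $\|z_\la(t)\|_2$. Thus $\om_\mu\ls\mu^{-5/8}$, $h_\mu\ls\mu^{-1/8}$ and $A_{1/6}^3\ls A_{1/4}$. It suffices to show that each wave $\psi=\phi_\la^\pm$ satisfies
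\begin{equation}\label{str}
\|\psi\|_{L^4L^\infty}\ls\la^{\frac38}n_\la,\qquad n_\la:=\|\psi\|_{L^\infty L^2}+\|D_t\psi-ic\psi_1\|_{L^1L^2}.
\end{equation}
Indeed, \eqref{wave2}, \eqref{dyen} and Minkowski's inequality give $\|\la^sn_\la\|_{\ell^2}\ls\|(\W,R)\|_{L^\infty\bH^s}$. The error in \eqref{inv} is acceptable at each time, since $\la^{s-3/8}h_\la^2\ls\la^{s-1/2}h_\la$. By Bernstein's inequality we may assume that $\la$ is large.

\subsection{Local smoothing}
Let $\ell=\la^{-3/4}$. We call a curve $x=\gamma(t)$ \emph{slow} if
\[
|\dot\gamma-\beta(t,\gamma)|\ls\la^{-\frac12}+\ell\|N(t)\|_\infty .
\]
Given such a curve, define
\[
\|g\|_{\cX^p}^p=\sup_{d\ge\ell}\frac1d\int_0^T\int_{|x-\gamma(t)|<d}|g|^p\,dx\,dt .
\]
An average at scale $d$ of averages at scale $d'$ is dominated by an average at scale $d+d'$. Hence these norms satisfy \eqref{av}, in either variable.

\begin{lemma}\label{l:ls}
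If $\epsilon$ is small and $\mu\le\epsilon\la$, then $\|z_\mu\|_{\cX^2}\ls\mu^{-3/8}$.
\end{lemma}

\begin{proof}
By \eqref{inv} and $h_\mu^2\ls A_{1/4}\mu^{-3/8}$, it suffices to consider a wave $\psi$ of frequency $\mu$. Let $\tilde c\ge1$ be a mollification of $c$ at scale $\mu^{-1}$. Then $|c-\tilde c|+\mu^{-1}|\tilde c_x|\ls\mu^{-1/2}A_{1/4}^2$. By \eqref{wave2}, the density $g=2\Re(\bar\psi_1\psi)$ satisfies
\[
\|g\|_{L^\infty L^1}+\|\D_tg+\D_x(\beta g+\tilde c|\psi|^2)\|_{L^1L^1}\ls\mu^{-\frac34}.
\]
Test this against $\Gamma=\arctan((x-\gamma(t))/d)$, with $d\ge\max(\ell,\mu^{-1})$. We get
\[
\iint\Gamma_x|\psi|^2\ls\mu^{-\frac34}+\iint\Gamma_x|\beta-\dot\gamma||g| .
\]
Here $\Gamma_x|\beta-\dot\gamma|\ls\|N\|_\infty+\la^{-1/2}\Gamma_x$. The first term contributes $O(\mu^{-3/4})$. Since $|\psi_1|\ls\mu^{1/2}k_\mu*|\psi|$, the second contributes $O(\epsilon^{1/2})\iint\Gamma_x|\psi|^2$, and is absorbed. The case $d<\mu^{-1}$ follows from $|\psi|\ls k_\mu*|\psi|$.
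\end{proof}

With $B=[x-5\ell,x+5\ell]$, define
\[
\sm(t,x)=\la^{\frac12}\sup_{y,y'\in B}|c(t,y)-c(t,y')|+\la^{\frac14}\inf_\zeta\frac1\ell\int_B|N(t,y)-\zeta|\,dy .
\]

\begin{lemma}\label{l:m}
Along every slow curve, $\int_0^T\sm(t,\gamma(t))\,dt\ls\epsilon^{\frac14}+\epsilon^{-\frac12}\theta^2+\la^{-\frac1{32}}$.
\end{lemma}

\begin{proof}
Let $\la_1=\epsilon\la$. For $\mu\le\la_1$, Lemmas \ref{l:ls} and \ref{l:multi} give $\|\D a^\mu\|_{\cX^1}\ls\mu^{1/4}$. For $\mu>\la_1$ we use $|a^\mu|\ls A_{1/4}^2\mu^{-1/2}$. So the oscillation of $c$ on $B$ has time integral $\ls\ell\la_1^{1/4}+\theta^2\la_1^{-1/2}$, as required.

For $N$, we interpolate Lemma \ref{l:ls} with $z_\mu\ls\mu^{-1/8}$, and use $z_\mu\ls A_{1/4}\mu^{-1/4}$ above $\la_1$. This gives, for all $\mu$,
\[
\|z_\mu\|_{\cX^3}\ls\tilde\om_\mu:=\mu^{-\frac7{24}}+\theta\min\big(\mu^{-\frac14},(\la_1\mu)^{-\frac18}\big).
\]
By Lemma \ref{l:aN} and \eqref{Nbd}, the mean oscillation of $N$ on $B$ has time integral at most a multiple of
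\[
\sum_\mu\min(1,\mu\ell)\big(\mu^{\frac12}\tilde\om_\mu^3+\|A_{\frac14}Y_\mu\|_{\cX^1}\big)+\theta^3\ell^{\frac12}\ls\ell^{\frac38}+\theta^2\la_1^{-\frac14}.
\]
Finally, $\la^{1/4}\ell^{3/8}=\la^{-1/32}$.
\end{proof}

Fix a small $\delta>0$. Choose $\epsilon$ small, and then $\theta$ and $\la^{-1}$ small. We can then ensure that the following are all at most $\delta$: the integral in Lemma \ref{l:m}, the norm $\|N\|_{L^1L^\infty}$, and the oscillation of $c$ on any $B$, which is $O(\ell^{1/4})$.

\subsection{The wave packet representation}
We rescale $x$, but not $t$, so that $\ell=1$. Then $\psi$ has frequency $\Lambda=\la^{1/4}$, we still have $\beta_x=N$, and
\[
(\D_t+\beta\D_x+ic\,\Omega(D))\psi=F .
\]
Here $\Omega$ is real, supported where $|\xi|\approx\Lambda$, and equal to $\mp\Lambda^{3/2}|\xi|^{1/2}$ on $[-16\Lambda,-\Lambda/16]$, with $|\Omega^{(k)}|\ls\Lambda^{2-k}$. The bound \eqref{str} becomes
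\[
\|\psi\|_{L^4L^\infty}\ls n:=\|\psi\|_{L^\infty L^2}+\|F\|_{L^1L^2}.
\]

Let $\chi\in C_c^\infty(-1,1)$ be real, and normalized so that
\[
\mathbf T\psi(x,\xi)=\int e^{i\xi(x-y)}\chi(y-x)\psi(y)\,dy
\]
is an isometry. Let $\tilde\beta,\tilde c$ be mollifications by an even nonnegative kernel supported in $(-1,1)$. Set $\fh=\tilde\beta\xi+\tilde c\,\Omega(\xi)$. Let $\sm_1$ be defined like $\sm$, with $B$ of radius $1$. We claim that
\begin{equation}\label{transport}
\big(\D_t+\fh_\xi\D_x-\fh_x\D_\xi+i(\fh-\xi\fh_\xi)\big)\mathbf T\psi=\mathcal E_1+\mathcal E_2,
\end{equation}
where
\[
\|\mathcal E_1\|_{L^1L^2}\ls n,\qquad\|\mathcal E_2(t,x,\cdot)\|_{L^2_\xi}\ls\sm_1(t,x)\|\psi(t)\|_{L^2(x-2,x+2)}.
\]

To see this, apply $\mathbf T$ to the equation. Replace $\beta(y)$ by $\tilde\beta(x)+\tilde\beta_x(x)(y-x)$, and $c(y)$ by $\tilde c(x)$. The remainders are $O(\Lambda^{-1}\sm_1)$ and $O(\Lambda^{-2}\sm_1)$, and they multiply $\D\psi$ and $\Omega(D)\psi$. By Plancherel's theorem in $\xi$ they go into $\mathcal E_2$, apart from $O(\Lambda^{-10})$ kernel tails, which go into $\mathcal E_1$. Next, $\mathbf T\D=\D_x\mathbf T$. Up to errors $O_{L^2}(\|\psi\|_2)$, integration by parts and $|\Omega''|\ls1$ give
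\[
\mathbf T[(y-x)\D\psi]=-\xi\D_\xi\mathbf T\psi,\qquad\mathbf T\Omega(D)\psi=\big(\Omega(\xi)+\Omega'(\xi)(D_x-\xi)\big)\mathbf T\psi .
\]
The remaining term $\tilde c_x\Omega(\xi)\D_\xi\mathbf T\psi$ in \eqref{transport} is itself of type $\mathcal E_2$. This proves the claim.

Let $\zeta\mapsto\zeta_t=(x_t,\xi_t)$ be the Hamilton flow of $\fh$. It preserves area, and every $x_t$ is a slow curve. Put
\[
\Sigma(t,\zeta)=\int_0^t(\xi\fh_\xi-\fh)(t',\zeta_{t'})\,dt',\qquad\Phi(t,\zeta)=e^{-i\Sigma}\,\mathbf T\psi(t,\zeta_t).
\]
Then $|\D_t\Phi|=|\mathcal E_1+\mathcal E_2|(t,\zeta_t)$. Note that $\sm_1(t,x)\le\sm(t,x')$ when $|x-x'|\le3$. By Cauchy--Schwarz and two applications of Lemma \ref{l:m},
\[
\|\mathcal E_2(t,\zeta_t)\|_{L^2_\zeta L^1_t}^2\le\delta\iiint\frac{|\mathcal E_2|^2}{\sm_1}\ls\delta\iiint\sm|\mathbf T\psi|^2\le\delta^2\|\Phi\|^2_{L^2_\zeta L^\infty_t}.
\]
The last norm is finite for a regular solution, so it can be absorbed. We obtain
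\begin{equation}\label{Phi}
\|\Phi(0)\|_{L^2}+\|\D_t\Phi\|_{L^2_\zeta L^1_t}\ls n .
\end{equation}

Let $\chi_1$ be smooth, equal to $1$ on $[-4,-\frac14]$, and supported in $[-8,-\frac18]$. Define
\[
\mathbf S(t)g(y)=\int e^{i\Sigma+i\xi_t(y-x_t)}\chi(y-x_t)\chi_1(\xi_t/\Lambda)g(\zeta)\,d\zeta .
\]
Then $\mathbf S(t)\Phi(t)=\mathbf T^*\chi_1(\xi/\Lambda)\mathbf T\psi$. The operator on the right is a multiplier which equals $1+O(\Lambda^{-10})$ on the spectrum of $\psi$. By Bernstein's inequality it suffices to bound $\mathbf S(t)\Phi(t)$.

\subsection{The dispersive estimate}
We show that the kernel of $\mathbf S(t)\mathbf S(t')^*$ is $O(|t-t'|^{-1/2})$. Parametrize the trajectories by $(x,\xi)=\zeta_{t'}$. The kernel is
\[
\iint e^{i\Theta}\chi(y-x_t)\chi(y'-x)\chi_1(\xi_t/\Lambda)\chi_1(\xi/\Lambda)\,d\xi\,dx,
\]
where $\Theta=\Sigma(t)-\Sigma(t')+\xi_t(y-x_t)-\xi(y'-x)$. Since $|\dot\xi|\ls\|N\|_\infty|\xi|+\sm$, the relevant trajectories keep their frequency in $[-16\Lambda,-\Lambda/16]$. There $\fh_{\xi\xi}$ has a fixed sign, and
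\[
|\fh_{\xi\xi}|\approx1,\qquad|\fh_{\xi\xi\xi}|\ls1,\qquad|\fh_{x\xi\xi}|\ls\delta,\qquad|\fh_{x\xi}|+|\fh_{xx}|+|\fh_{xx\xi}|+|\fh_{xxx}|\ls\sm+\|N\|_\infty .
\]
The last quantity has integral $O(\delta)$ along each trajectory. Differentiating Hamilton's equations once in $\xi$, Gronwall's inequality gives
\[
\D_\xi\xi_t=1+O(\delta),\qquad|\D_\xi x_t|\approx|t-t'|.
\]
After a second differentiation, the source terms in the equations for $x$ and $\xi$ have integrals $O(|t-t'|)$ and $O(\delta|t-t'|)$. Hence $|\D_\xi^2x_t|\ls|t-t'|$ and $|\D^2_\xi\xi_t|\ls\delta|t-t'|$.

Since $\D_\xi(\Sigma(t)-\Sigma(t'))=\xi_t\D_\xi x_t$, we have
\[
\D_\xi^2\Theta=-\D_\xi x_t\,\D_\xi\xi_t+(y-x_t)\D_\xi^2\xi_t .
\]
This has size $\approx|t-t'|$ where $|y-x_t|\le1$. For fixed $x$, both $x_t$ and $\xi_t$ are monotone in $\xi$. So this region is an interval, and the amplitude has bounded variation. Van der Corput's lemma, followed by integration over $|x-y'|\le1$, proves the kernel bound.

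The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality now give $\|\mathbf S(t)g\|_{L^4L^\infty}\ls\|g\|_2$. By \eqref{Phi}, $\Phi$ has norm $O(n)$ in the space $V^2$ of $L^2$ valued functions of bounded quadratic variation. We use the embedding $V^2\subset U^4$ for continuous functions \cite{KT,HHK}. It writes $\Phi$ as a combination, with coefficients of $\ell^1$ norm $O(n)$, of step functions $\sum1_{I_j}g_j$ with $\sum\|g_j\|_2^4\le1$. Applying the last bound on each $I_j$ proves \eqref{str}, and with it Proposition \ref{p:str}.

\section{Bilinear estimates}\label{s:bil}

Below $s=\frac58$ we lose the bound $A_{1/4}\in L^2$. Instead we use the null structure of the cubic terms.

\begin{proposition}\label{p:bil}
Assume \eqref{Kstar} on $[0,T]$. Let $\om^0$ be of class $[0.55,0.65]$, with $\om^0_1\ge1$, $\|z_\la(0)\|_2\le\om^0_\la$ and $\|\la^{7/12}\om^0_\la\|_{\ell^2}\le K$. If $T\le T(K,K_*)$, then
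\[
\|z_\la\|_{L^\infty L^2}\ls\om^0_\la,\qquad\|z_\la\|_{L^6L^\infty}\ls_K\la^{\frac5{12}}\om_\la^0 .
\]
\end{proposition}

For waves $\psi,\psi'$ of frequencies $\mu\ge\nu$ and arbitrary signs, set
\[
\cN(x,x')=\psi_0(x)\overline{\psi'_{-1}(x')}-\psi_{-1}(x)\overline{\psi'_0(x')},\qquad\varpi(y)=\nu\langle\nu y\rangle^{-\frac52}.
\]
Let $\om=C_1\om^0$, with $C_1=C_1(K_*)$ large. We make the bootstrap assumptions
\begin{equation}\label{boot}
\|z_\la\|_{L^\infty L^2}\le\om_\la,\qquad\iiint\varpi(x-x')|\cN|^2\,dx\,dx'\,dt\le\nu^{-\frac12}\om_\nu^2\om_\mu^2 .
\end{equation}
For a regular solution they hold for a short time, and the best constants in them depend continuously on $T$. It therefore suffices to improve them. Until the last step, constants may depend on $C_1$ and $K$. We write $d_\la=\la^{7/12}\om_\la\in\ell^2$.

\subsection{Consequences of the bootstrap assumptions}
As a bilinear form in $\psi$ and $\bar\psi'$, $\cN$ has symbol $(\tau-\tau')/\tau\tau'$.

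Suppose first that $\nu\approx\mu$. Consider a bilinear form in $\psi,\bar\psi'$ with a smooth symbol of order zero which vanishes at $\tau=\tau'$; the last condition is void for opposite signs. Dividing the symbols, we bound this form pointwise by a multiple of
\[
\mu^{\frac12}\iint k_\mu(y)k_\mu(y')|\cN(x-y,x-y')|\,dy\,dy' .
\]
So its $L^2_{t,x}$ norm is
\begin{equation}\label{null0}
\ls\mu^{\frac14}\om_\mu^2\ls\mu^{-\frac13}\om_\mu,
\end{equation}
even if the symbol depends boundedly on $(t,x)$. In particular, $\|\D_x|\psi|^2\|_{L^2_{t,x}}\ls\mu^{5/4}\om_\mu^2$. The inequality $\|g\|_\infty^3\ls\|g\|_1\|g_x\|_2^2$ for $g=|\psi|^2$ then gives $\|\psi\|_{L^6L^\infty}\ls\mu^{5/12}\om_\mu$. In \eqref{inv} we have $h_\mu^2\ls\mu\om_\mu^2\ls\mu^{5/12}\om_\mu$ by Bernstein's inequality. Therefore
\begin{equation}\label{L6}
\|h_\mu\|_{L^6}\ls\mu^{\frac5{12}}\om_\mu=\mu^{-\frac16}d_\mu,\qquad\|A_{\frac16}\|_{L^6}\ls1 .
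\end{equation}

Still for $\nu\approx\mu$, let $g,g'\in\{Y,U,\mu^{1/2}R,\mu^{1/2}V\}$ and $j\le1$. Then
\begin{equation}\label{null}
\begin{gathered}
\|\D_\alpha(\bar g'_\mu\,\D_\alpha^jg_\nu)\|_{L^2_{t,x}}\ls\mu^{j+\frac23}\om_\mu,\\
\|Y_\nu\D_\alpha\bar R_\mu-R_\nu\D_\alpha\bar Y_\mu\|_{L^2_{t,x}}+\|\bar V_\mu\D_\alpha U_\nu-\bar U_\mu\D_\alpha V_\nu\|_{L^2_{t,x}}\ls\mu^{\frac16}\om_\mu .
\end{gathered}
\end{equation}
To prove this, distribute the derivatives and insert Lemma \ref{l:inv}, with the same $\kappa_0$ in both factors. At negative $x$ frequencies we have $U=\frac12\sum\psi_0$ and $V=\frac12\sum\psi_{-1}$, summed over all waves. The symbols of the main terms contain the factor $\tau^2-\tau'^2$, respectively $\tau-\tau'$, so \eqref{null0} applies. The normalized errors are bounded by $\|h_\mu^2\|_{L^2}\om_\mu\ls\mu^{-1/3}\om_\mu$.

Now suppose that $\nu\le\mu/L_0$, with $L_0=L_0(K_*)$ large. We may take $L\gg L_0$. The symbol $\tau\tau'/(\tau-\tau')$ is then smooth and of size $\nu^{1/2}$. So $\psi(x)\bar\psi'(x')$ obeys the same weighted bound as $\nu^{1/2}\cN$. We use \eqref{inv}, whose errors contribute $\|h_\nu^2\|_{L^2}\om_\mu$, to get
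\begin{equation}\label{pair}
\|z_\mu\,\cM_\nu z_\nu\|_{L^2_{t,x}}\ls\nu^{\frac14}\om_\nu\om_\mu=\nu^{-\frac13}d_\nu\om_\mu .
\end{equation}

\subsection{The source terms}

\begin{lemma}\label{l:q2}
Under \eqref{boot}, $\|Q_\la\|_{L^{3/2}(0,T)}\ls\om_\la$.
\end{lemma}

\begin{proof}
For $q^4$ use Lemma \ref{l:q} and \eqref{L6}.

\emph{The term $q^1$.} Consider a term of $\cT_1^\la$ or $\la^{1/2}\cT_2^\la$ with frequencies $\nu_1\le\nu_2\le\la$. If $\nu_1<\la/L$, its $L^2$ norm is
\[
\ls\nu_1^{\frac12}(\nu_2/\nu_1)^\varepsilon h_{\nu_2}\|z_\la\cM_{\nu_1}z_{\nu_1}\|_2 .
\]
Here we argue as in Lemma \ref{l:multi}. We use $|\delta_yg_{\nu_1}|\ls\nu_1|y|\cM_{\nu_1}g_{\nu_1}$ for $|y|\le\nu_1^{-1}$, and Cauchy--Schwarz in $y$ for $|y|>\nu_1^{-1}$. By \eqref{L6} and \eqref{pair}, the $L^{3/2}$ norm in time is $\ls(\nu_1/\nu_2)^{1/6-\varepsilon}d_{\nu_1}d_{\nu_2}\om_\la$, which is summable.

If $\nu_1\ge\la/L$, we group the terms as $\{g,Y,\bar R\}-\{g,R,\bar Y\}$, where $g$ is $Y$ or $R$ and the frequency in each slot is fixed. By \eqref{id3}, the projection of this difference is
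\[
iP\big[g\D\bar P(Y\bar R-R\bar Y)+Y\D\bar P(g\bar R)-R\D\bar P(g\bar Y)-g(Y\bar R_\alpha-R\bar Y_\alpha)\big].
\]
Each term is bounded by \eqref{L6} for the outer factor and \eqref{null} for the rest.

For the last part of $q^1$ we use $|a^\mu|\ls h_\mu\cM_\mu z_\mu$. For comparable inputs this follows from the integral formula and Cauchy--Schwarz. For $\nu\le\mu/8$ it follows from $\{R_\nu,\bar R_\mu\}=i\bar R_\mu\D R_\nu$. Now $a^{(\nu)}-a^{(\la)}$ only involves $a^\mu$ with $\la\ls\mu\le\nu/L_0$. By \eqref{L6} and \eqref{pair}, $\|a^\mu Y_\nu\|_{L^{3/2}L^2}\ls\mu^{-1/2}\om_\nu$, which sums as required.

\emph{The term $G_1$ in $q^2$.} By \eqref{null} and \eqref{pair}, the part of $G_1$ whose antiholomorphic input has frequency $\mu$ is $O(\mu^{1/6}\om_\mu)$ in $L^2_{t,x}$. So $\|\osc_\la G_1\|_{L^2_{t,x}}\ls\la^{1/6}\om_\la$, and we use $\osc_\la\kappa\ls h_\la$.

\emph{The remaining terms.} We have $\osc_\la\kappa\ls o_\la+h_\la^2$ and $\|\osc_\la G_2\|_2\ls A_{1/6}\la^{-1/6}\om_\la$, so the contribution of $h_\la^2$ is acceptable. It remains to prove that
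\[
\|o_\la\osc_\la H\|_{L^{3/2}L^2}\ls\la^{-\frac12}\om_\la,\qquad H\in\{a,a^{(\la)},G_2\}.
\]
Each $H$ is built from terms $\bar P[\bar g_\mu\D g_\nu]$ and their conjugates, with $\nu\le4\mu$ and $g\in\{R,V\}$. For fixed $\mu$, the terms with $\nu<\mu/L$ sum to $O(\mu^{-1/3}\om_\mu)$ in $L^2_{t,x}$, by \eqref{pair}. Let $H^\mu$ be the sum of the other terms. By \eqref{null} and \eqref{oscP},
\begin{equation}\label{H}
\|\osc_\la H^\mu\|_{L^2_{t,x}}\ls\la^{-1}\mu^{\frac23}\om_\mu,\qquad\osc_\la H^\mu\ls h_\mu\cM_\la z_\mu .
\end{equation}
Since $0.65<\frac23$, everything except the $H^\mu$ with $\mu>L\la$ contributes $O(\la^{-1/3}\om_\la)$ to $\|\osc_\la H\|_{L^2_{t,x}}$. This suffices, because $o_\la\ls h_\la$.

For $\mu>L\la$ we split the sum defining $o_\la$. The terms with $\nu\ge\mu/L$ add up to $O(h_\mu)$. With the first bound in \eqref{H}, they contribute $\la^{-1}\mu^{1/2}\om_\mu$. For $\nu<\mu/L$ we use the second bound, together with \eqref{pair} and
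\[
\|\cM_{\nu\wedge\la}z_\nu\,\cM_\la z_\mu\|_2\ls\max(1,\nu/\la)^{\frac34}\|z_\mu\cM_\nu z_\nu\|_2 ,
\]
which follows by comparing the weights. After summation in $\nu$, these terms contribute $(\mu/\la)^{3/4}\mu^{-1/2}\om_\mu\le\la^{-1}\mu^{1/2}\om_\mu$. The sum in $\mu$ converges since $0.55>\frac12$.
\end{proof}

\subsection{The interaction Morawetz estimate}
For a wave $\psi$ of frequency $\la$, let $\tilde c\ge1$ be a mollification of $1+\frac12(a+a^{(\la)})$ at scale $\la^{-1}$. We claim that $D_t\psi_k=i\tilde c\,\psi_{k+1}+\mathcal R_k$, where
\begin{equation}\label{flux}
\|\mathcal R_k\psi_j\|_{L^1_{t,x}}+\big\|(|N|+\la^{-\frac12}|\tilde c_x|)\psi_k\psi_j\big\|_{L^1_{t,x}}\ls T^{\frac13}\la^{\frac{j+k}2}\om_\la^2 .
\end{equation}
Since $|\psi_k|\ls\la^{k/2}o_\la$, the mollification error and the $\tilde c_x$ term are controlled by $q^3_\la$. Lemma \ref{l:q2} therefore handles them, as well as the last term in \eqref{wave}. For $N$ use \eqref{Nbd} and \eqref{L6}. The middle term in \eqref{wave} leads to a product of waves of opposite signs, to which \eqref{null0} applies. Its coefficient satisfies
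\[
\|a-a^{(\la)}\|_{L^2_{t,x}}\ls\|h_\la\|_{L^2}\om_\la\ls T^{\frac13}\la^{-\frac34}.
\]
This proves \eqref{flux}.

Define real densities by
\[
\mathsf n=|\psi_{-1}|^2,\qquad\mathsf p+i\mathsf q=\bar\psi_0\psi_{-1},\qquad\mathsf e=|\psi_0|^2+\Re(\bar\psi_{-1}\psi_1).
\]
Using $\D_x\psi_k=-i\psi_{k+2}$ we obtain, up to the errors in \eqref{flux},
\[
2D_t\mathsf p=-\D_x(\tilde c\,\mathsf n),\qquad D_t\mathsf e=-\D_x(\tilde c\,\mathsf p),\qquad D_t\mathsf q=\tilde c\,(2|\psi_0|^2-\mathsf e),\qquad D_t\mathsf n=2\tilde c\,\mathsf q .
\]
Since $\int\mathsf e\,dx=2\|\psi\|_2^2$, the second identity gives
\begin{equation}\label{mass}
\|\psi(t)\|_2^2=\|\psi(0)\|_2^2+O(T^{\frac13}\om_\la^2).
\end{equation}

Return to the pair $\psi,\psi'$, and evaluate primed densities at $x'$. With $\Gamma(y)=\int_0^y\varpi$, set
\[
I=\iint2\Gamma(x-x')(\mathsf p\mathsf e'-\mathsf e\mathsf p')+\varpi(x-x')(\mathsf q\mathsf n'+\mathsf n\mathsf q')\,dx\,dx' .
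\]
Then $|I|\ls\nu^{-1/2}\|\psi\|_2^2\|\psi'\|_2^2$, with an absolute constant. Note that
\[
|\cN|^2=|\psi_0|^2\mathsf n'+\mathsf n|\psi_0'|^2-2\mathsf p\mathsf p'+2\mathsf q\mathsf q'.
\]
The four identities therefore give
\[
\frac{dI}{dt}=\iint\varpi\Big[(\tilde c+\tilde c')|\cN|^2+(\tilde c-\tilde c')\big(\mathsf n(\mathsf e'-|\psi_0'|^2)-\mathsf n'(\mathsf e-|\psi_0|^2)\big)\Big]dx\,dx'+\mathrm{Err}.
\]
The error consists of the terms in \eqref{flux} and of advection terms. In the latter, $(\beta(x)-\beta(x'))\D$ is applied to $\Gamma$ or $\varpi$, which gives $O(\|N\|_\infty)$ or $O(\nu\|N\|_\infty)$. Hence
\[
\|\mathrm{Err}\|_{L^1}\ls T^{\frac13}\nu^{-\frac12}\om_\nu^2\om_\mu^2 .
\]
Further, $|\tilde c(x)-\tilde c'(x')|\ls A_{1/6}^2\nu^{-1/3}\langle\nu(x-x')\rangle^{1/3}$ and $|\psi'_k|\ls\nu^{k/2}h_\nu$. So the term containing $\tilde c-\tilde c'$ is $O(A_{1/6}^2h_\nu^2\nu^{-4/3}\om_\mu^2)$. By \eqref{L6} it obeys the same bound as $\mathrm{Err}$.

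We now close the bootstrap. Let $C_*$ denote constants depending only on $K_*$, and take $T$ small in terms of $C_1$ and $K$. By \eqref{mass}, $\|\phi^\pm_\la\|_{L^\infty L^2}\le C_*\om^0_\la$. Integrating $dI/dt$ then bounds the triple integral in \eqref{boot} by $C_*\nu^{-1/2}(\om^0_\nu\om_\mu^0)^2$. By \eqref{inv},
\[
\|z_\la\|_{L^\infty L^2}\le C_*\om^0_\la+C_*\la^{-\frac1{24}}\om_\la .
\]
The last term is at most $\frac14\om_\la$ for $\la\ge\la_0(K_*)$. For $\la\le\la_0$ we have $\|z_\la\|_2\le C_*\om^0_\la$, by \eqref{Kstar} and $\om_1^0\ge1$. Thus \eqref{boot} is improved if $C_1$ is large. Together with \eqref{L6}, this proves Proposition \ref{p:bil}.

\section{Local well-posedness}\label{s:lwp}

We abbreviate $\mathbf u=(\W,R)$, and assume $K_0\ge2$. Suppose that \eqref{Kstar} holds with $K_*=2K_0$, and that $\|\mathbf u\|_{L^\infty\bH^{7/12}}\le C(K_0)$. By \eqref{low} and interpolation, $\mathbf u$ is H\"older continuous in time with values in $\bH^{13/24}$. So for $T\le T(K_0)$, \eqref{Kstar} holds with $K_*=K_0+1$. This closes the bootstrap on \eqref{Kstar} in both arguments below.

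\subsection{Bounds for regular solutions}
Consider regular data as in Theorem \ref{t:lwp}. We bootstrap \eqref{Kstar} and the bound $\|A_{1/4}\|_{L^3}\le\theta_0\le1$. Proposition \ref{p:energy} bounds the $\bH^{5/8}$ norm by a constant $K(K_0)$, and we choose $\theta_0$ so that Proposition \ref{p:str} applies. It gives $\|A_{1/4}\|_{L^3}\le C(K_0)T^{1/12}$, which closes the bootstrap for small $T$. The same two propositions now give (ii). The case $s=\frac78$ controls $\int A_{1/2}\,dt$. By \cite{HIT}, the solution therefore stays regular on $[0,T]$, and
\[
\|\mathbf u\|_{L^\infty\bH^n}\ls\|\mathbf u(0)\|_{\bH^n},\qquad n=1,2,\dots,
\]
with constants which also depend on $\|\mathbf u(0)\|_{\bH^{7/8}}$.

Let $\mathcal U$ be a small ball around the given data. Then all data in $\mathcal U$, and their truncations at sufficiently high frequencies, are admissible with uniform bounds. To prove (iii) for regular data, we join them by a segment and apply Proposition \ref{p:energy} to the linearized solutions along it.

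For this we need the weak norm of \eqref{var} to be equivalent to $\|(w,r)\|_{\bH^{1/4}}$. By duality from \eqref{toep}, multiplication by a bounded holomorphic function is bounded on the holomorphic part of $\dot H^{-1}\cap\dot H^{-1/4}$. Also, $R_\alpha w=(Rw)_\alpha-Rw_\alpha$ has norm $\ls\|w\|_{H^{1/4}}$ in $\dot H^{-1}$, and in $L^{4/3}\subset\dot H^{-1/4}$. The equivalence follows.

\subsection{Rough solutions}
We use the frequency envelope argument of \cite{AIT,primer}. Let $\mathbf u^k$ be the solution with data $P_{\le2^k}\mathbf u_0$, and let $c_k\in\ell^2$ be a slowly varying envelope for the dyadic $\bH^s$ norms of $\mathbf u_0$. Take $s_1=\frac78$ if $s<\frac78$, and an integer $s_1>s$ otherwise. The bounds above give
\[
\|\mathbf u^k\|_{L^\infty\bH^{s_1}}\ls2^{(s_1-s)k}c_k,\qquad\|\mathbf u^{k+1}-\mathbf u^k\|_{L^\infty\bH^{-3/4}}\ls2^{-(s+\frac34)k}c_k .
\]
So the piece of $\mathbf u^{k+1}-\mathbf u^k$ at frequency $2^j$ has $\bH^s$ norm $\ls2^{-\varepsilon|j-k|}c_k$, for some $\varepsilon>0$. Hence $\mathbf u^k$ converges in $C([0,T];\bH^s)$ to a solution $\mathbf u$, and
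\[
\|\mathbf u-\mathbf u^k\|_{L^\infty\bH^s}\ls\|c_{\ge k}\|_{\ell^2}.
\]
These tails are uniformly small along any convergent sequence of data. For fixed $k$, $\mathbf u^k$ depends continuously on the data by \cite{HIT}. This proves (i). The bounds (ii) and (iii) pass to the limit, and Theorem \ref{t:lwp} follows.

\subsection{Solutions below the threshold}
We prove Theorem \ref{t:apriori}. For regular data, let $\om^0$ be the $[0.55,0.65]$ envelope of $\|z_\la(0)\|_2$, plus $\min(\la^{-0.55},\la^{-0.65})$. Proposition \ref{p:bil} and the bootstrap on \eqref{Kstar} give the stated bounds for $t\le T(K_0)$, as long as the solution is regular. Since they include the case $s=\frac58$, Theorem \ref{t:lwp} continues the solution up to time $T(K_0)$.

For rough data, the solutions $\mathbf u^k$ share a common envelope, and are uniformly Lipschitz in time with values in $H^{-1}$. A subsequence converges in $C([0,T];\bH^{13/24}_{\rm loc})$. The corresponding functions $a$ and $b$ converge weakly in $L^2$ and are bounded in $H^{7/12}$, so they converge locally uniformly. We may therefore pass to the limit in \eqref{ww}, written as
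\[
\W_t+(b(1+\W))_\alpha=\bar R_\alpha,\qquad R_t+bR_\alpha=i-icf .
\]
The limit inherits the envelope bounds, and so it is continuous in $\bH^s$.

Finally, for data of size $\epsilon$ in $\bH^{7/12}$, apply \eqref{scaling} with $\Lambda=\epsilon^{-12}$. The rescaled data have $K_0\ls1$, so the original lifespan is $\gtrsim\Lambda^{1/2}=\epsilon^{-6}$.

\subsection{Sharpness}
We prove Theorem \ref{t:sharp}. The equation $(i\D_t+\frac18\D^2)\mathsf U=-\frac12|\mathsf U|^2\mathsf U$ has the solitons $\mathsf U_\sigma=2^{-1/2}\sigma\operatorname{sech}(\sigma\alpha)e^{i\sigma^2t/8}$. Put
\[
y_\sigma(t,\alpha)=\epsilon e^{i(t-\alpha)}\mathsf U_\sigma(\epsilon^2t,\epsilon(\alpha-t/2)).
\]
Let $W_0$ be a smooth frequency cutoff of $y_\sigma(0)$ to $|\xi+1|\le\frac12$. We take the data $\W_0=\D_\alpha W_0$ and $R_0=\W_0/(1+\W_0)$, which correspond to the holomorphic velocity potential $Q_0=W_0$. They lie within $O(\epsilon^{3/2})$ of the wave packet ansatz in every Sobolev norm. The NLS approximation theorem of Ifrim--Tataru \cite[Theorems 3 and 4]{ITnls} then says the following. For fixed $\sigma$ and $t_0$ and small $\epsilon$, the solution exists for $0\le t\le t_0\epsilon^{-2}$, and $W=\D_\alpha^{-1}\W$ satisfies
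\[
\|W(t)-y_\sigma(t)\|_{L^2}=O(\epsilon^{\frac54}).
\]

Take $\sigma=1$ and $\sigma=1+\delta$, and let $t_0=8\pi/((1+\delta)^2-1)$. At time zero the two solutions differ by $O((\delta+\epsilon)\epsilon^{1/2})$ in each Sobolev norm, and their spectra lie in $\xi\le-\frac12$. At time $t_0\epsilon^{-2}$ the solitons have opposite phases. The solutions then differ by $\gtrsim\epsilon^{1/2}$ in $L^2$ at frequencies near $-1$. Moreover, pairing $W$ with $y_\sigma$, whose $L^1$ norm is $O(1)$, gives $A_{1/4}\gtrsim\epsilon$. So the scale invariant integral $\int A_{1/4}^2dt$ is $\gtrsim t_0$.

Now apply \eqref{scaling} with $\Lambda^{1/2}T=t_0\epsilon^{-2}$. In any of the norms in the theorem, the distance between the two solutions grows on $[0,T]$ by a factor $\gtrsim(\delta+\epsilon)^{-1}$. The data have $\bH^s$ norm
\[
\ls\Lambda^{s-\frac12}\epsilon^{\frac12}=C(\delta,T)\,\epsilon^{\frac52-4s}.
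\]
Since $s<\frac58$, the theorem follows by letting first $\epsilon$ and then $\delta$ tend to zero.

\end{document}
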